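\documentclass[11pt]{article}
\usepackage[textwidth=6in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lrconjecture}[theorem]{Conjecture LR+}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{plain}[theorem]{}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qal}{\mathbb{Q}^{\mathrm{al}}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
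\newcommand{\cW}{\mathcal{W}}
\newcommand{\CM}{\mathsf{CM}}
\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\Rep}{\mathsf{Rep}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\spe}{sp}

\begin{document}
\title{The conjecture of Langlands and Rapoport\\ for Shimura varieties of pre-abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Langlands and Rapoport, in its original form and in Milne's functorial form LR+, for every Shimura variety of pre-abelian type at every hyperspecial prime. There is no twist, and no condition on the centre, the derived group, the weight, or the reflex field. The proof uses the recently proved rationality conjecture for CM abelian varieties.
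\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\hfill\begin{minipage}{4.5in}
\emph{For various reasons it is to be expected that the L-functions associated to these Shimura varieties can be expressed in terms of the L-functions associated to automorphic forms on the group defining the variety and on certain related groups.}\\
\hspace*{\fill}Langlands 1976.
\end{minipage}
\bigskip

To carry out this programme one needs a description of the points of a Shimura variety over finite fields. Langlands and Rapoport (1987) conjectured one. At a prime $p$ of good reduction, the set $\Sh_p(\F)$ of points over an algebraic closure $\F$ of $\F_p$ should be a disjoint union of sets of the form
\[
I_\phi(\Q)\backslash X_p(\phi)\times X^p(\phi),
\]
indexed by the ``$G$-motives'' $\phi$ over $\F$. Milne (2009a) sharpened this to his Conjecture LR+, which asks for a canonical bijection $\cL(G,X)\to\Sh_p(G,X)(\F)$, functorial in $(G,X)$. His main theorem (ibid., 6.5, 6.6) treats Shimura varieties of PEL-type and, under two further hypotheses, those of Hodge type.

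A Shimura datum is of \emph{pre-abelian type} if it has the same adjoint datum as a datum of Hodge type. This means that its simple factors are of types $A$, $B$, $C$, $D^{\R}$, or $D^{\mathbb H}$. The class is larger than that of abelian type: it contains the data of type $D^{\mathbb H}$ with simply connected derived group, whose half-spin local systems do not come from abelian varieties.

\begin{main}
Let $p$ be any prime, and let $(G,X)$ be a Shimura $p$-datum of pre-abelian type.
\begin{enumerate}
\item[(a)] Conjecture LR+ holds. There is a canonical bijection $\cL(G,X)\to\Sh_p(G,X)(\F)$ commuting with $G(\A_f^p)$, $Z(\Q_p)$, and the Frobenius operator, and these bijections commute with all morphisms between such data.
\item[(b)] The conjecture of Langlands and Rapoport holds for $(G,X)$ in its usual form, stated with the quasimotivic gerb (Kisin 2017, 3.3.7).
\end{enumerate}
\end{main}

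These are Theorems \ref{main} and \ref{gerb}. They fall short of the full conjecture in that types $E_6$, $E_7$, and mixed $D$ are omitted.

The proof takes place on the generic fibre. In Sections 1 and 3, I define a set $\cY(G,X)$ in the same way as $\cL(G,X)$, but with a local Shimura variety in place of $X_p(\phi)$. In Section 4, I show that every special point is the base point of a unique $p$-adic uniformization map. For adjoint groups this comes from abelian varieties. To lift it to $G$, I embed $G$ in $\Res_{F/\Q}G_F$ for a totally real field $F$ so large that the period domain has no nontrivial finite \'etale coverings (Section 2). In Section 5, I show that the maps based at different special points agree, by joining the points through Shimura subvarieties of type $A_1$. The result is a functorial injection of $\cY(G,X)$ into the Shimura variety, for which no hypothesis at $p$ is needed (Theorem \ref{unif}). Section 6 reduces it modulo $p$.

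Part (b) is not a formal consequence of (a). For groups that do not split over a CM-field, one has to show that the adelic structure on the quasimotivic gerb is the one given by motives. I do this in Section 7 by comparing two Taniyama cocycles.

\subsection*{Some history}

Kisin (2017) proved the conjecture for Shimura varieties of abelian type and $p>2$, except that the action of $I_\phi(\Q)$ is conjugated by an unspecified element of $I_\phi^{\ad}(\A_f)$. Kisin, Shin, and Zhu (2021) included $p=2$, and controlled this twist well enough to count points, but did not remove it. Reimann (1997) proved the exact statement for certain quaternionic Shimura varieties. See also Vasiu 2012 and, for the basic locus, Shen and Wu 2026.

In 2026, preprints of OpenAI proved Milne's rationality conjecture and the Hodge conjecture for CM abelian varieties. This made the original argument of Langlands and Rapoport for simple PEL-types $A$ and $C$ unconditional, and Milne (2026, 3.13, 3.14) poses the case of abelian type with rational weight as a problem. From these preprints I use only Theorem \ref{mot} below, which follows from either of them.

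The canonical integral models are due to Kisin (2010) and Kim and Madapusi Pera (2016) for abelian type, and to Madapusi and Youcis (2026) for pre-abelian type and $p>2$; see also Vasiu 1999. I assume them only for abelian type. Madapusi and Youcis announce work of Lee and Madapusi on uniformization and point counting for their models.

Several of the ideas are borrowed. Enlarging the totally real field to obtain subvarieties of type $A_1$ is the method of Piatetski-Shapiro, Borovoi (1984), and Milne (1983), and Milne (2009a, \S6) suggests applying it to this conjecture. The connectedness of period domains was applied to uniformization by Gleason, Lim, and Xu (2022); for the passage to subvarieties compare Kim 2025. Lemma \ref{codim} adapts the dimension count of Caraiani and Scholze (2017, \S4.2), and Lemma \ref{curves} adapts the familiar argument that rationally connected varieties are simply connected. The vanishing of the cocycle in Section 7 follows Tate and Deligne (Deligne 1982).

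\subsection*{Notations and conventions}

We fix a prime $v$ over $p$ of $\Qal\subset\mathbb C$, with completion $C$ and residue field $\F$, and a $\Qal$-isomorphism $C\approx\mathbb C$. We put $\Gamma=\Gal(\Qal/\Q)$, with decomposition group $\Gamma_v$ and complex conjugation $\iota$. The field of fractions of the Witt ring $W(\F)$ is $B(\F)$. Realizations are homological.

A Shimura datum $(G,X)$ is required to satisfy only (2.1.1.1--3) of Deligne 1979. It is a \emph{$p$-datum} if $G$ is given a reductive model over $\Z_{(p)}$. Its reflex field is $E$, the centre of $G$ is $Z$, and $Z(\Q)^-$ is the closure of $Z(\Q)$ in $Z(\A_f)$. We often omit $X$ from the notation, and write
\[
\Sh(G)=G(\Q)\backslash X\times G(\A_f)/Z(\Q)^-
\]
for the set of $C$-points at infinite level. Compact open subgroups $K$ are always sufficiently small. If $G\to G'$ is an embedding of Shimura data, then for every $K$ there is a $K'\supset K$ such that $\Sh_K(G)\to\Sh_{K'}(G')$ is a closed immersion (Deligne 1971, 1.15). We use without comment that $G(\Q)$ is dense in $G(\R)$.

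For a totally real field $F$, we put $G^F=\Res_{F/\Q}G_F$ and $X^F=X^{\Hom(F,\R)}$. The datum $(G,X)$ embeds in $(G^F,X^F)$, which is of pre-abelian type if $(G,X)$ is.

\section{Special motives over $\F$}

\subsection{The category of motives}

Let $\tilde S=\varprojlim\tilde S^L$, where $\tilde S^L=\Res_{L/\Q}\Gm$ and $L$ runs over the number fields in $\Qal$. With its canonical cocharacter $\mu$, it is universal among $\Q$-tori with a cocharacter. The Serre group $S$ is the quotient of $\tilde S$ by a connected subgroup $N$. The Betti realization identifies the category $\CM$ of CM-motives over $\Qal$ with $\Rep(S)$. The Weil-number protorus $P\subset S$ is generated by the Galois conjugates of the average of $\mu$ under $\Gamma_v$.

\begin{theorem}[Milne, OpenAI]\label{mot}
There is a canonical tannakian category $\Mot(\F)$ over $\Q$, with realizations in $\A_f^p$-modules and in isocrystals, and an exact tensor functor $R\colon\CM\to\Mot(\F)$, such that
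\begin{enumerate}
\item[(a)] the fundamental group of $\Mot(\F)$ is $P$, and $R$ induces the inclusion $P\subset S$;
\item[(b)] $R$ is compatible with the \'etale and crystalline realizations;
\item[(c)] $h_1$ embeds the isogeny category of abelian varieties over $\F$ as a full subcategory, compatibly with duals, with realizations, and with the reduction of CM abelian varieties.
\end{enumerate}
\end{theorem}

Milne (2009b; see also 2009a, \S2) derives this from the rationality conjecture for CM abelian varieties, which is proved in OpenAI 2026a; see Milne 2026, 1.5, 1.12. Alternatively, by OpenAI 2026b and Milne 1999, the numerical motives of abelian varieties have these properties.

By (a), $V\mapsto\Hom(\mathbf 1,RV)$ is a $\Q$-valued fibre functor on $\Rep(S/P)$. It differs from the Betti functor by an $S/P$-torsor $\mathcal T$.

Let $V$ be a representation of $\tilde S$. An open subgroup of the inertia group at $v$ acts on $V_{\Q_p}$ through local class field theory and the reflex norm of $\mu$, normalized as for the Tate module of a CM abelian variety. This representation is crystalline, and we let $D(V)$ denote its filtered isocrystal. On $\Rep(S)$, the functor $D$ is the crystalline realization (Blasius 1994).

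\subsection{Isomorphisms of special motives}

A special point $x\in X$ defines a homomorphism $\rho_x\colon\tilde S\to G$ with $\rho_x\circ\mu=\mu_x$. Hence it defines a $G$-isocrystal $D_x=D\circ\rho_x^*$ with a Hodge filtration $\xi_x$.

The homomorphism $\rho_x$ need not factor through $S$, but $\rho_x^{\ad}$ does, and so $\rho_x|N$ is central. If $y$ is a second special point, then $\rho_x$ and $\rho_y$ agree in $G^{\ab}$, and so they agree on the connected group $N$. Therefore
\[
s\cdot g=\rho_y(s)\,g\,\rho_x(s)^{-1}
\]
is an action of $S$ on the variety $G$. Let $G^P$ be the fixed locus of $P$, and define the affine $\Q$-scheme
\[
I(x,y)=G^P\wedge^{S/P}\mathcal T,\qquad I_x=I(x,x).
\]
Thus $I(x,y)(\Q)$ is the set of algebra homomorphisms $R(\cO(G))\to\mathbf 1$. We call its elements \emph{isomorphisms} $\eps\colon x\to y$. Multiplication in $G$ makes them into a groupoid. An isomorphism has realizations $\eps^p\in G(\A_f^p)$ and $\eps_p\colon D_x\to D_y$. When $\rho_x$ and $\rho_y$ factor through $S$, these are the isomorphisms of $G$-motives $R\circ\rho_x^*\to R\circ\rho_y^*$.

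\begin{plain}\label{props}
The construction is functorial in $(G,X)$, and has the following properties.
\begin{enumerate}
\item[(a)] $S$ acts on $I(x,y)$ with fixed locus $G^S=\{g\mid g\rho_xg^{-1}=\rho_y\}$. Thus each $q\in G(\Q)$ is an isomorphism $x\to qx$, and $I_x$ contains every maximal torus through which $x$ factors.
\item[(b)] For $\ell\ne p$, the $\ell$-adic realization identifies $I(x,y)$ with $G^P$ over $\Q_\ell$. Hence $I_x$ is connected and reductive. If $x$ and $y$ factor through a subgroup $H$ and $\eps_\ell\in H(\Q_\ell)$, then $\eps$ comes from $H$.
\item[(c)] The isomorphisms $x\to y$ for $G^F$ are the points of $I(x,y)(F)$.
\item[(d)] $I(x,y)\to I(x^{\ad},y^{\ad})$ is a $Z$-torsor. Indeed, if $P$ fixes $g$ modulo $Z$, then $s\mapsto(s\cdot g)g^{-1}$ maps $P$ to the finite group $Z\cap G^{\der}$, and so is trivial.
\item[(e)] For a Siegel datum, the isomorphisms $x\to y$ are the quasi-isogenies between the reductions of the two abelian varieties that respect the polarizations up to $\Q^\times$. By the positivity of the Rosati involution and (d), $(I_x/Z)(\R)$ is compact for every datum of pre-abelian type.
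\end{enumerate}
\end{plain}

\begin{lemma}\label{lift}
If $\eps\colon x\to y$ carries $\xi_x$ to $\xi_y$, then $\eps\in G(\Q)$ and $y=\eps x$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of characters $\chi$ of $S$ such that some function of weight $\chi$ on $I(x,y)_{\Qal}$ is nonzero at $\eps$. It is stable under $\Gamma$, because $\eps$ is rational. The two filtrations are split by $\mu$, and so the hypothesis says that $\mu(t)\cdot\eps$ has a limit at one end of $\Gm$. Hence the nonzero integers $\langle\chi,\mu\rangle$, $\chi\in\Sigma$, all have the same sign. The weight cocharacter acts trivially on $I(x,y)$, so $\langle\iota\chi,\mu\rangle=-\langle\chi,\mu\rangle$. These integers are therefore all zero. As the conjugates of $\mu$ generate $S$, we get $\Sigma=\{0\}$. Now apply \ref{props}(a).
\end{proof}

\begin{lemma}\label{tori}
Let $I$ be a connected reductive group over $\Q$ with $I^{\ad}(\R)$ compact. Any two maximal tori $T,T'$ of $I$ are conjugate under $I(F)$ for some totally real field $F$.
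\end{lemma}

\begin{proof}
We may suppose that $I$ is simply connected. Maximal tori of a compact Lie group are conjugate, and their Weyl groups are realized in the group. Hence every geometric component of the transporter from $T$ to $T'$ has a real point. It follows that a component is defined over a totally real field $F_0$, and that it is a $T$-torsor with points at all real places. After enlarging $F_0$, we may suppose that $T$ is a power of the norm-one torus of a totally imaginary quadratic extension. The torsor is then given by totally positive elements of $F_0$ modulo norms, and we adjoin their square roots.
\end{proof}

\section{Period domains}

In this section, analytic spaces are Berkovich spaces, and $C',C_1,\ldots$ are complete algebraically closed extensions of $C$.

\begin{plain}\label{local}
Let $G$ be a reductive group over $\Q_p$, let $\mu$ be a minuscule cocharacter, and let $D$ be a $G$-isocrystal whose class lies in $B(G,\mu^{-1})$. We speak of the Newton point and the degree (Kottwitz invariant) of a $G$-bundle on the Fargues--Fontaine curve, meaning those of the corresponding isocrystal. A point $\xi$ of the flag variety $\Fl$ of filtrations of type $\mu$ on $D_C$ defines a modification $\cE_\xi$, of degree $0$, of the bundle $\cE$ attached to $D$. The \emph{period domain} $\Omega\subset\Fl$ is the open set where $\cE_\xi$ is trivial. It depends only on the adjoint data.

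The trivializations form a $G(\Q_p)$-torsor $M\to\Omega$, the local Shimura variety (Scholze and Weinstein 2020, Lectures 23, 24). For $K_p$ compact open, $M/K_p\to\Omega$ is, locally on $\Omega$, a disjoint union of finite \'etale coverings.

Gleason and Louren\c co (2022, Theorem 1.1 and \S3) prove the following over every $C'$.
\begin{enumerate}
\item[(a)] $\Omega$ is connected. Hence every component of $M/K_p$ maps onto $\Omega$.
\item[(b)] Let $G$ be quasi-split, and suppose that the Newton point of a $G$-bundle is bounded, modulo the centre, by the Galois average of a dominant cocharacter $\eta$. Then the semistable bundles are dense among its modifications of type $\eta^{-1}$.
\end{enumerate}
\end{plain}

\subsection{Generic points}

For an extension of valued fields, let $d$ denote the transcendence degree of the residue extension plus the rational rank of the quotient of the value groups. It is additive in towers. For a point $z$ of a smooth analytic space $V$, let $d(z)$ be its value for the completed residue field $\mathcal H(z)$ over the base field. Then $d(z)\le\dim V$, and we call $z$ \emph{generic} if equality holds. The generic points are dense, and smooth maps preserve them.

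\begin{lemma}\label{generic}
Let $U$ be open in a connected smooth analytic space $V$ without boundary.
\begin{enumerate}
\item[(a)] If $U$ contains all generic points, then it is connected.
\item[(b)] If $U$ is dense after every extension of the base field, then it contains all generic points.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We show by induction on the dimension that the set of generic points is connected. For a curve, it is obtained by removing the points of types 1 and 4, which are end points. In general, it suffices to prove the statement for an \'etale neighbourhood of each point. We may therefore suppose that $V$ is a fibration in connected curves over a connected smooth space (Berkovich 1993, 3.7.2). The induced map on generic points is open and surjective with connected fibres, and the induction applies.

(b) Let $z$ be generic. Near $z$ there is a map $f$ to affine space of the same dimension that sends $z$ to the Gauss point $\zeta$ of a polydisc. The fibre $f^{-1}(\zeta)$ has dimension $0$, and so is discrete. Extend the base field to some $C'\supset\mathcal H(z)$, and let $z'$ be the tautological rational point over $z$. The open polydisc of the same polyradius about $f(z')$ lies over $\zeta$. Hence a neighbourhood of $z'$ lies over $z$, and this neighbourhood meets $U_{C'}$.
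\end{proof}

\begin{lemma}\label{codim}
Let $G$ be split over a finite extension $k$ of $\Q_p$, and let $\cE$ be a semistable $G$-bundle on the curve for $k$ and $C'$. Let $\Fl$ be the variety of its modifications of a given minuscule type at one point, and suppose that these have degree $0$. If $d(z)\ge\dim\Fl-1$, then $\cE_z$ is trivial.
\end{lemma}

\begin{proof}
Over the completed algebraic closure $C_1$ of $\mathcal H(z)$, fix an isomorphism from $\cE_z$ to a bundle $\cE'$ defined by an isocrystal. Let $\nu'$ be its Newton point, and let $n=2\sum_\omega\langle\omega,\nu'\rangle$, where $\omega$ runs over the fundamental weights. Each $\langle\omega,\nu'\rangle$ is $\ge0$. Since the degree is $0$, it is a positive integer if the corresponding simple root is nonzero on $\nu'$. Thus $n\ge2$ unless $\cE'$ is trivial, and it suffices to prove that $d(z)+n\le\dim\Fl$.

The unipotent part of $\Aut(\cE')$ is an iterated extension of spaces $H^0(\mathcal V)$, where the vector bundles $\mathcal V$ have positive slopes and total degree $n$ in the usual sense (Fargues and Scholze 2021, III.5.1). A subsheaf $\mathcal V'\subset\mathcal V$ of colength one has slopes $\ge0$, so $H^0(\mathcal V)$ is an extension of the affine line by $H^0(\mathcal V')$. Hence the unipotent part is an iterated extension of $n$ affine lines and some $\Q_p$-vector spaces. Choose a generic point on each line in succession. This gives an automorphism $g$ of $\cE'$ over some $C_2\supset C_1$ such that $d(C_3/C_1)\ge n$ for every intermediate field $C_3$ over which $g$ is defined.

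Compose $\cE\dashrightarrow\cE_z\approx\cE'$ with $g$. The result exhibits $\cE$ as a modification of $\cE'$, and so gives a point of a flag variety of the same dimension as $\Fl$. This point is defined over a field $C_3\subset C_2$ with $d(C_3/C')\le\dim\Fl$. As $\cE$ is semistable, its automorphism group does not grow with the field, and so the composite $\cE\dashrightarrow\cE'$ is itself defined over $C_3$. It determines $z$, and then $g$. Therefore $C_3\supset C_1$ and $d(z)+n\le d(C_3/C')$.
\end{proof}

\subsection{Finite \'etale coverings}

\begin{lemma}\label{curves}
Let $U$ be open in a product $\Fl=\Fl_1\times\cdots\times\Fl_r$ of flag varieties. Suppose that $U$ contains every point $z$ with $d(z)\ge\dim\Fl-1$ whose projection to $\prod_{j\ne i}\Fl_j$ is generic for some $i$. Then $U$ is connected, and all its finite \'etale coverings are split.
\end{lemma}

\begin{proof}
Connectedness follows from \ref{generic}(a). Let $\Fl_i$ be homogeneous under the connected reductive group $H_i$, and put $H=\prod H_i$. Choose $(a_i,b_i)$ in the open $H_i$-orbit of $\Fl_i\times\Fl_i$. The two points lie in a common big cell, and so are joined by a map $\mathbb P^1\to\Fl_i$. Moving one coordinate at a time, we obtain a chain $c$ of $r$ complete rational curves from $a=(a_i)$ to $b=(b_i)$.

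The set $H'$ of points $h$ of $H$ with $hc\subset U$ is open, because $c$ is proper. It contains every generic $h$. Indeed, the $i$th curve gives an equivariant map $H\times\mathbb P^1\to\Fl$, whose fibres have dimension $\dim H+1-\dim\Fl$. The image $z$ of a point over $h$ therefore has $d(z)\ge\dim\Fl-1$. Its projection to $\prod_{j\ne i}\Fl_j$ is the image of $h$ under an orbit map, and so is generic.

Let $\tilde U\to U$ be a connected finite Galois covering with group $A$. Then $J=(\tilde U\times\tilde U)/A$ is a connected covering of $U\times U$ of degree $|A|$. The map $e\colon h\mapsto(ha,hb)$ from $H$ to the open orbit in $\Fl\times\Fl$ is open. Its fibres are connected, since an intersection of two parabolic subgroups is connected. Applying \ref{generic}(a) twice, we see that $e^*J$ is connected, and that it remains so over $H'$. On the other hand, a finite \'etale covering of $H'\times\mathbb P^1$ comes from $H'$. Transport along $hc$ therefore gives a section of $e^*J$ over $H'$, and so $|A|=1$.
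\end{proof}

\begin{proposition}\label{simply}
Let $(G,\mu,D)$ be as in \ref{local}, and let $k$ be an extension of $\Q_p$ of sufficiently large finite degree that splits $G$. Then all finite \'etale coverings of the period domain of $\Res_{k/\Q_p}G_k$, for the diagonal data, are split.
\end{proposition}

\begin{proof}
Let $r=[k:\Q_p]$, let $\nu$ be the dominant Newton point of $D$, and let $\bar\eta$ be the Galois average of the dominant conjugate $\eta$ of $\mu^{-1}$. On the curve for $k$, we have a bundle $\cE$ under the split group $G_k$, with Newton point $r\nu$. It is to be modified at $r$ distinct points, with types $\eta_1^{-1},\ldots,\eta_r^{-1}$. Here the $\eta_i$ are the dominant Galois conjugates of $\eta$, and $\sum\eta_i=r\bar\eta$.

Write $\bar\eta-\nu=\sum c_\alpha\alpha^\vee$ with $\alpha$ simple and $c_\alpha\ge0$. Let $H$ be the standard Levi subgroup whose simple roots are those with $c_\alpha>0$ or $\langle\alpha,\nu\rangle=0$. It contains the centralizer of $\nu$, so $\cE$ comes from an $H$-bundle $\cE_H$ with Newton point $r\nu$. The degree of $\cE_H$ is the class of $\sum\eta_i$: the difference vanishes rationally and lies in the torsion-free kernel of $\pi_1(H)\to\pi_1(G)$.

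If a simple root $\alpha$ of $H$ has $c_\alpha=0$, then
\[
0\le\langle\alpha,\bar\eta\rangle=\sum\nolimits_\beta c_\beta\langle\alpha,\beta^\vee\rangle\le0 .
\]
Hence $\alpha$ vanishes on every $\eta_i$, and $c_\beta=0$ for every neighbour $\beta$ of $\alpha$. Thus, on each simple factor of $H^{\ad}$, either all $c_\alpha$ are positive, or $\nu$ and all the $\eta_i$ vanish. For large $r$, it follows that
\[
r\nu\le\sum\nolimits_{j\ne i}\eta_j\quad\text{modulo the centre of $H$, for every $i$.}
\]
By \ref{local}(b) and \ref{generic}(b), a generic modification of $\cE_H$ at all points but the $i$th is semistable. Lemma \ref{codim} now shows that the period domain $\Omega_H$ satisfies the hypothesis of Lemma \ref{curves}.

As all the $\eta_i$ are dominant, there is one parabolic subgroup with Levi factor $H$ under which the flag variety of $H$ sweeps out a Zariski-open subset of that of $G$. This subset is a bundle of affine spaces, with a section, over the flag variety of $H$. Let $U$ be its part over $\Omega_H$. For $\xi\in U$, the bundle $\cE_\xi$ has a parabolic reduction whose Levi quotient is trivial (Chen, Fargues, and Shen 2021, Lemma 2.6). It is therefore trivial, because $H^1(\cO)=0$ on the curve. Thus $U$ lies in the period domain of $G$, and it contains all the generic points. By \ref{generic}(a), a connected covering of the period domain remains connected over $U$.

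It remains to split a finite \'etale covering of $U$. It is split on the section $\Omega_H$, and on every geometric fibre by the Riemann existence theorem (L\"utkebohmert 1993). Locally on $\Omega_H$, exhaust $U$ by relative closed polydiscs. By base change for compact maps (Berkovich 1993, 5.3.1), each sheet over $\Omega_H$ extends uniquely over each of these polydiscs, and hence over $U$.
\end{proof}

\section{Conjecture LR+}

\subsection{The set $\cY(G,X)$}

Let $(G,X)$ be a Shimura datum. For a special point $x$, let $M_x\to\Omega_x$ be the local Shimura variety of $(G,\mu_x,D_x)$. By construction, it has a base point $m_x$ over $\xi_x$. Put
\[
Y_x=M_x(C)\times G(\A_f^p),\qquad o_x=(m_x,1).
\]
This is a right $G(\A_f)$-torsor over $\Omega_x(C)$, and $Y_x/K$ is the set of $C$-points of an analytic space \'etale over $\Omega_x$. An isomorphism $\eps\colon x\to y$ defines a bijection $(\eps_p,\eps^p)\colon Y_x\to Y_y$. For $q\in G(\Q)$, we have $q\,o_x=o_{qx}\,q$. Define
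\[
\cY(G,X)=\Bigl(\bigsqcup\nolimits_{x\text{ special}}Y_x\Bigr)\Big/\!\sim,\qquad
a\sim\eps az\quad(\eps\text{ an isomorphism},\ z\in Z(\Q)^-).
\]
The Weil group $\cW$ of $E_v$ acts on each $M_x(C)$ through the Weil descent datum, and so $\cW\times G(\A_f)$ acts on $\cY(G,X)$.

We say that $G$ has \emph{induced centre} if $Z$ is a product of tori $\Res_{L/\Q}\Gm$. We then let $\Delta$ denote the profinite group $Z(\A_f)/Z(\Q)^-$. Every Shimura datum embeds in one with induced centre: embed $Z$ in such a product $Z^\sharp$, and put $G^\sharp=G\times^ZZ^\sharp$.

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(a)] For an embedding $G\subset G'$ of Shimura data, $\cY(G)\to\cY(G')$ is injective.
\item[(b)] We have $\cY(G^\sharp)=\cY(G)\cdot G^\sharp(\A_f)$. If $g\in G^\sharp(\A_f)$ and $\Sh(G)g$ meets $\Sh(G)$, then $\cY(G)g=\cY(G)$.
\item[(c)] If $G$ has induced centre, then $\cY(G)/\Delta=\cY(G^{\ad})$, and $\Sh(G)\to\Sh(G^{\ad})$ is a $\Delta$-torsor.
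\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $\eps a=bz$, where $a$ and $b$ come from $G$, $\eps$ is an isomorphism for $G'$, and $z\in Z'(\Q)^-$. By \ref{props}(b), $\eps$ comes from $GZ'$. As $S$ acts trivially on $GZ'/G$, the image of $\eps^p$ in this group is rational, and hence so is that of $z^p$.

We may move a rational factor of $z$ into $\eps$, and so suppose that $z$ lies in the closure of an arithmetic subgroup $U$ of $Z'(\Q)$. By Chevalley's theorem (1951), the closure of such a group, in the $\A_f$-points or the $\A_f^p$-points, is $U\otimes\hat\Z$ and contains no further rational points. The same holds for the image of $U$ in $GZ'/G$. Since $\otimes\,\hat\Z$ is exact, $z\in U\cdot((U\cap G)\otimes\hat\Z)$. We may therefore suppose that $z\in Z(\Q)^-$. Then $\eps^p\in G(\A_f^p)$, and so $\eps$ comes from $G$.

(b) Every point of $X^\sharp$ is $G^\sharp(\Q)$-conjugate to a point of $X$, which gives the first statement. The hypothesis on $g$ implies that $g\in G(\A_f)\,q\,Z^\sharp(\Q)^-$ with $q\in G^\sharp(\Q)$ and $qX=X$. Conjugation by $q$ is an automorphism of $(G,X)$. Hence, if $a$ comes from $G$, so does $q^{-1}aq\sim aq$.

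(c) By Hilbert's Theorem 90 and Lang's theorem, $G\to G^{\ad}$ is surjective on points over $\Q$, $\R$, and $\A_f$. By \ref{props}(d), isomorphisms lift as well. Both statements follow.
\end{proof}

\subsection{Statement of the conjecture}

Now let $(G,X)$ be a $p$-datum. Let $X_p(x)$ be the set of $p$-integral structures on $D_x$. If the Frobenius map of $D_x$ is written $b\sigma$, this is
\[
\{g\in G(B(\F))/G(W(\F))\mid g^{-1}b\,\sigma(g)\in G(W(\F))\,\sigma\mu_0(p)^{-1}\,G(W(\F))\},
\]
where $\mu_0$ is a cocharacter over $W(\F)$ in the class of $\mu_x$. (Milne writes $\mu_0$ for $\sigma\mu_0$; the map $b\sigma$ identifies the two sets.) The Frobenius operator is $\Phi=(b\sigma)^{[E_v:\Q_p]}$. Using the same relation as before, define
\[
\cL(G,X)=\Bigl(\bigsqcup\nolimits_{x\text{ special}}X_p(x)\times G(\A_f^p)\Bigr)\Big/\!\sim .
\]
When the weight is rational and the connected centre splits over a CM-field, each $\rho_x$ factors through $S$, and this is the set of Milne 2009a, \S3. In general it is the set defined by the groupoid of Pfau (ibid., \S6).

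Let $\Sh_p(G,X)$ denote the canonical integral model of $\varprojlim_{K^p}\Sh_{G(\Z_p)K^p}(G,X)$.

\begin{lrconjecture}[Milne 2009a, 3.5]
There are canonical bijections $\cL(G,X)\to\Sh_p(G,X)(\F)$, functorial in $(G,X)$, that commute with $G(\A_f^p)$, $Z(\Q_p)$, and $\Phi$.
\end{lrconjecture}

\section{Uniformization at a special point}

In this section and the next, $(G,X)$ is a Shimura datum, with no condition at $p$.

Let $x$ be special. The Serre group acts through $\rho_x^{\ad}$ on the compact dual of $X$, and the flag variety of $D_x$ is the twist of the compact dual by the crystalline fibre functor. The comparison isomorphisms between the crystalline, de Rham, and Betti realizations on $\CM$ identify the two varieties over $C\approx\mathbb C$, and identify $\xi_x$ with $x$. We obtain an isomorphism $\theta_x$ from the formal completion of $\Omega_x$ at $\xi_x$ to that of $\Sh_K(G)$ at $[x,1]$. It is functorial in $(G,X,x)$.

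\begin{definition}
A \emph{uniformization at $x$} is a $G(\A_f)$-equivariant map $u_x\colon Y_x\to\Sh(G)$ with $u_x(o_x)=[x,1]$ such that each map $Y_x/K\to\Sh_K(G)$ is analytic and induces $\theta_x$ at $o_x$.
\end{definition}

\begin{lemma}\label{unique}
There is at most one uniformization at $x$. Uniformizations commute with all morphisms of Shimura data. If $q\in G(\Q)$, then $u_x\circ q^{-1}$ is a uniformization at $qx$.
\end{lemma}

\begin{proof}
By \ref{local}(a), every component of $Y_x/K$ contains a point $o_xg$. Hence an equivariant analytic map from $Y_x$ to a Shimura variety is determined by its formal germ at $o_x$. Now use the functoriality of $\theta_x$.
\end{proof}

\begin{theorem}\label{exist}
A Shimura datum of pre-abelian type has a uniformization at every special point.
\end{theorem}

\begin{proof}
\emph{Siegel data.} Take the uniformization map of Rapoport and Zink (1996, 6.21) for the reduction of the abelian variety at $x$. Their period map records the Hodge filtration in a trivialization of de Rham homology that is horizontal for the Gauss--Manin connection. So does the complex period map. Since formal parallel transport is algebraic, the germ at $o_x$ is $\theta_x$.

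\emph{Subdata.} Let $G\subset G'$, and suppose that $G'$ has a uniformization at $x\in X$. Choose $K'$ so that $\Sh_K(G)$ is closed in $\Sh_{K'}(G')$. Its inverse image in the smooth space $Y_x/K$ is Zariski closed, and contains the formal neighbourhood of every point $o_xg$. It is therefore the whole space, and we obtain a uniformization for $G$. This proves the theorem for data of Hodge type.

\emph{Adjoint data.} If $G\to G'$ induces an isomorphism of adjoint data, then the two period domains are equal, and $Y'_x=Y_x\times^{G(\A_f)}G'(\A_f)$. A uniformization for $G$ therefore extends by equivariance to one for $G'$. Every special point of an adjoint datum of pre-abelian type is rationally conjugate to one coming from a datum of Hodge type. This proves the theorem for adjoint data.

\emph{The general case.} Choose a totally real field $F$ such that $F\otimes\Q_p$ is a field $k$ as in Proposition \ref{simply}. By the step on subdata, we may replace $G$ with $(G^F)^\sharp$. Thus $G$ has induced centre, and the finite \'etale coverings of $\Omega_x$ are split.

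For $\xi\in\Omega_x(C)$, consider the equivariant maps from the fibre of $Y_x$ at $\xi$ to $\Sh(G)$ that lift $u_{x^{\ad}}$. By \ref{formal}(c), they form a $\Delta$-torsor $\mathcal D_\xi$. Let $K^{\ad}$ be the image of $K$ in $G^{\ad}(\A_f)$, and let $\Delta_K$ be the image of $K\cap Z(\A_f)$ in $\Delta$. Then $\Sh_K(G)\to\Sh_{K^{\ad}}(G^{\ad})$ is a finite \'etale $\Delta/\Delta_K$-torsor. Pull it back to $Y_x/K$. The Hecke correspondences give it a descent datum along the \'etale surjection $Y_x/K\to\Omega_x$, and it descends to a finite \'etale torsor with fibres $\mathcal D_\xi/\Delta_K$.

This torsor has a unique section whose value at $\xi_x$ is the class of $o_xg\mapsto[x,g]$. The sections are compatible as $K$ shrinks, and they define $u_x$. Its germ is $\theta_x$, because $\Sh_K(G)$ is \'etale over $\Sh_{K^{\ad}}(G^{\ad})$.
\end{proof}

The construction shows that $u_x$ does not depend on the isomorphism $C\approx\mathbb C$.

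\section{The map $\cY(G,X)\to\Sh(G,X)$}

\begin{theorem}\label{unif}
Let $(G,X)$ be of pre-abelian type. The uniformizations define an injective $G(\A_f)$-equivariant map
\[
u\colon\cY(G,X)\to\Sh(G,X),
\]
functorial in $(G,X)$. A point lies in its image if and only if its image in $\Sh(G^{\ad})$ lies in $u(\cY(G^{\ad}))$.
\end{theorem}

Call $\eps\colon x\to y$ \emph{geometric} if $u_y\circ\eps=u_x$. The map $u$ is defined exactly when all isomorphisms are geometric. The elements of $G(\Q)$ are geometric by Lemma \ref{unique}. The property can be tested after an embedding, and it is preserved by morphisms that induce isomorphisms of adjoint data.

\subsection{Shimura varieties of abelian type}

\begin{lemma}\label{siegel}
If $(G,X)$ embeds in the product of a Siegel datum and a toral datum, then $u$ is defined and injective.
\end{lemma}

\begin{proof}
For a torus $T$, both sets are $T(\A_f)/T(\Q)^-$. For a Siegel datum, a point of $Y_x$ is an abelian scheme over $\cO_C$ up to isogeny, with a polarization up to $\Q^\times$, a level structure, and a quasi-isogeny modulo $p$ from the reduction at $x$. The map $u_x$ forgets the quasi-isogeny. Two points therefore have the same image if and only if they differ by a quasi-isogeny between the reductions at $x$ and $y$ that respects the polarizations. By \ref{props}(e), these are the isomorphisms $x\to y$. The statement passes to products, and to subdata by \ref{formal}(a).
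\end{proof}

\begin{lemma}\label{abelian}
Let $(G,X)$ be of abelian type.
\begin{enumerate}
\item[(a)] If $\xi\in\Omega_x(C)$ is fixed by a maximal torus $T$ of $I_x$, then there are a special point $y$ and a geometric isomorphism $\eps\colon x\to y$ with $\eps\xi=\xi_y$.
\item[(b)] Every isomorphism is geometric.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There is a datum $(G_1,X_1)$ of Hodge type with an isogeny $G_1^{\der}\to G^{\der}$ that identifies the adjoint data. After a rational conjugation, $x^{\ad}$ lifts to $X_1$. Then $x$ lifts to a datum for $G_2=(G_1\times_{G^{\ad}}G)^\circ$, and $G_2$ embeds in $G_1\times G_2^{\ab}$. It suffices to treat $G_2$, and so we may suppose that Lemma \ref{siegel} applies to $G$.

Choose $a=(m,1)\in Y_x$ over $\xi$, and write $u_x(a)=[y,g]$. For $t\in T(\Q)$, we have $ta=at'$ with $t'\in G(\A_f)$ and $t'_\ell=t_\ell$. As $t$ is geometric, $t'$ lies in the stabilizer $g^{-1}G(\Q)_y\,g\cdot Z(\Q)^-$ of $[y,g]$. Since $T(\Q)$ is Zariski dense in $T$, the Zariski closure of $Z\cdot G(\Q)_y$ has the same rank as $G$. Thus a maximal $\Q$-torus centralizes $y$, and $y$ is special. Now $u_x(a)=u_y(o_yg)$, and the injectivity of $u$ gives $\eps$.

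(b) Given $\eps\colon x\to y$, apply (a) to $\eps^{-1}\xi_y$ to obtain a geometric $\eps_1\colon x\to y_1$. Then $\eps\eps_1^{-1}\in G(\Q)$ by Lemma \ref{lift}, and so $\eps$ is geometric.
\end{proof}

\subsection{Chains of subvarieties of type $A_1$}

Let $T$ be a maximal torus of $G$ through which $x$ factors. Let $F'$ be a CM-field, Galois over $\Q$, that splits $T/Z$, and let $F$ be its largest totally real subfield. Complex conjugation acts as $-1$ on the roots of $T$. Hence, for each root $\alpha$, the subgroup $H_\alpha$ generated by $T$ and the root groups of $\pm\alpha$ is defined over $F$.

We work with $G^F$. The fixed points of $T^F$ in the flag variety of $D_x$ are indexed by the Weyl conjugates $\mu'$ of $\mu_x$; we denote them $\xi(\mu')$. The modification at $\xi(\mu')$ comes from a $T^F$-bundle whose Newton point is the $\Gamma_v$-average of $\mu'-\mu_x$. Let $\Xi$ be the set of $\mu'$ for which this average is zero, that is, for which $\xi(\mu')\in\Omega_x$. Call two distinct elements of $\Xi$ \emph{adjacent} if they are conjugate under the Weyl group of $\Res_{F/\Q}H_\alpha$ for some $\alpha$.

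\begin{lemma}\label{graph}
The graph $\Xi$ is connected.
\end{lemma}

\begin{proof}
We may work modulo the centre. A cocharacter of $T^F$ is a family $(\mu'_\tau)$ of cocharacters of $T$ indexed by $\Gal(F/\Q)$. For $\kappa\in\Gal(F'/\Q)$, put $a_\kappa=\kappa^{-1}\mu'_{\kappa|F}$. Then $a_{\iota\kappa}=-a_\kappa$, and $\Gamma$ acts by translating the indices. Thus $\Xi$ consists of the families $(a_\kappa)$ with each $a_\kappa$ in a given minuscule Weyl orbit, and with a given sum over each coset $\Gamma_v\kappa$. The Weyl group of $\Res_{F/\Q}H_\alpha$ applies the reflection $s_\alpha$ to any set of pairs $\{a_\kappa,a_{\iota\kappa}\}$.

Let $a,b\in\Xi$, and suppose that $a_\kappa\ne b_\kappa$. These two cocharacters are conjugate, and so do not lie in a common closed chamber. Hence there is a root $\alpha$ with $\langle\alpha,a_\kappa\rangle=1$ and $\langle\alpha,b_\kappa\rangle=-1$. As the sums over $\Gamma_v\kappa$ agree, some $\kappa'$ in this coset has $\langle\alpha,a_{\kappa'}\rangle<\langle\alpha,b_{\kappa'}\rangle$. After exchanging $(a,b,\alpha)$ with $(b,a,-\alpha)$ if necessary, we have $\langle\alpha,a_{\kappa'}\rangle=-1$ and $\langle\alpha,b_{\kappa'}\rangle\ge0$.

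Apply $s_\alpha$ to $a$ at the indices in the set $\{\kappa,\kappa',\iota\kappa,\iota\kappa'\}$. The changes at $\kappa$ and $\kappa'$ are $-\alpha^\vee$ and $\alpha^\vee$, so the new family lies in $\Xi$. For an invariant inner product, $(a_\kappa,b_\kappa)$ increases strictly and $(a_{\kappa'},b_{\kappa'})$ does not decrease. Thus $\sum_\kappa(a_\kappa,b_\kappa)$ increases. After finitely many such steps, $a=b$.
\end{proof}

\begin{proposition}\label{geom}
For a datum of pre-abelian type, every isomorphism is geometric.
\end{proposition}

\begin{proof}
We may suppose that $G$ has induced centre. The adjoint datum is of abelian type, and so, by \ref{abelian}(b), $u_y\circ\eps$ and $u_x$ lift the same map to $\Sh(G^{\ad})$. They differ by a function $\Omega_x(C)\to\Delta$. Modulo each $\Delta_K$ this function is analytic, and so it is a constant $\delta(\eps)$. We have to show that $\delta=1$.

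The function $\delta$ is multiplicative, and trivial on $G(\Q)$. Its value can be computed at $o_x$. Hence its triviality can be tested in $G^F$, and it is trivial on isomorphisms coming from a subdatum of abelian type.

First let $\eps\in I_x(\Q)$, and let $T$ be a maximal torus of $G$ through which $x$ factors. By \ref{props}(e), $\eps$ is semisimple. By Lemma \ref{tori}, it is conjugate in some $I_x(F)$ to an element of $T(F)\subset G^F(\Q)$. Since $\delta$ takes values in a commutative group, $\delta(\eps)=1$.

Now let $\eps\colon x\to y$ be arbitrary, and let $y$ factor through the maximal torus $T'$. Choose $F'$ and $F$ as above, so large that $\eps^{-1}T'\eps$ and $T$ are conjugate in $I_x(F)$. From now on we work with $G^F$. After multiplying $\eps$ by an element of $I_x(F)$, we may suppose that $T^F$ fixes $\eps^{-1}\xi_y$. Then $\eps^{-1}\xi_y=\xi(\mu')$ with $\mu'\in\Xi$. By Lemma \ref{lift}, it suffices to prove the following for all $\mu'\in\Xi$:
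\begin{quote}
$(*)$\quad there is an isomorphism $\eps_1\colon x\to y_1$ with $\delta(\eps_1)=1$ and $\eps_1\xi(\mu')=\xi_{y_1}$.
\end{quote}

This holds for $\mu_x$. Suppose that it holds for $\mu'$, and let $\mu''$ be adjacent to $\mu'$ through $\alpha$. The torus $T_1=\eps_1T^F\eps_1^{-1}$ of $I_{y_1}$ fixes $\xi_{y_1}$. By Lemma \ref{lift} and the density of $T_1(\Q)$, it is a maximal torus of $G^F$ through which $y_1$ factors. The isomorphism $T^F\to T_1$ is defined over $\Q$, is induced over $\Q_\ell$ by an inner automorphism of $G^F$, and carries $\mu'$ to $\mu_{y_1}$. It therefore carries the roots of $\Res_{F/\Q}H_\alpha$ to the roots of a $\Q$-subgroup $H\supset T_1$ of $G^F$.

The group $H^{\ad}$ is $\Q$-simple of type $A_1$, and $\mu_{y_1}$ is not central in $H$. Hence $H$ and $y_1$ define a Shimura subdatum, which is of abelian type (Deligne 1979, 2.3.10). The point $\eps_1\xi(\mu'')$ lies in its period domain, because the corresponding $H$-bundle has degree $0$ and Newton point $0$. It is fixed by $T_1$, and so \ref{abelian}(a) gives an isomorphism $\eps_2\colon y_1\to y_2$ for $H$ carrying it to $\xi_{y_2}$. Then $\eps_2\eps_1$ satisfies $(*)$ for $\mu''$. Lemma \ref{graph} completes the proof.
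\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
The map $u$ is defined by Proposition \ref{geom}, and is functorial by Lemma \ref{unique}. By \ref{formal}(b), the inverse image of $\Sh(G)$ in $\cY(G^\sharp)$ is $\cY(G)$, and its translates cover $\cY(G^\sharp)$. With \ref{formal}(a), this shows that $u$ is injective for $G$ if and only if it is injective for $G^\sharp$. By \ref{formal}(c), this holds if and only if it is injective for $G^{\ad}$. Injectivity thus depends only on the adjoint datum, and it holds for data of Hodge type by Lemma \ref{siegel}. The last statement holds for $G^\sharp$ by \ref{formal}(c), and hence for $G$.
\end{proof}

\section{Proof of Conjecture LR+ for pre-abelian type}

Throughout this section, $(G,X)$ is a $p$-datum of pre-abelian type. By Kisin 2017, 4.6.6, we may choose a $p$-datum $(G_1,X_1)$ of Hodge type with the same adjoint datum, and with the same completed reflex field as the adjoint datum.

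\subsection{The action of the Weil group}

We shall use the theorem on the conjugation of special points (Milne and Shih 1982, Conjecture CM; proved in Milne 1983 and Borovoi 1984). Combined with Deligne 1982, it reads as follows.
\begin{quote}
Suppose that $\rho_x$ factors through $S$, and let $w$ be an automorphism of $\mathbb C$ fixing $E$. Then there are a special point $y$ and an isomorphism $\beta\colon w\circ\rho_x^*\to\rho_y^*$ of tensor functors $\Rep(G)\to\CM$ such that $w[x,1]=[y,g]$. Here $g\in G(\A_f)$ is the composite of $w$ and $\beta$ on the \'etale realizations.
\end{quote}

Let $w$ lie in the Weil group at $v$. The reduction of $wA$ is a Frobenius twist of the reduction of $A$. The Frobenius quasi-isogenies therefore define an isomorphism of tensor functors
\begin{equation}\label{frob}
f_w\colon R\to R\circ w .
\end{equation}
It is natural because its $\ell$-adic realization, which is $w$, is natural.

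\begin{proposition}\label{weil}
The map $u\colon\cY(G,X)\to\Sh(G,X)$ commutes with $\cW$.
\end{proposition}

\begin{proof}
For Siegel data this is part of Rapoport and Zink 1996, 6.21. For tori it is Lubin--Tate theory together with the reciprocity law. The statement passes to products and to subdata. It also passes from $G$ to $G'$ along a morphism that identifies the adjoint data and the completed reflex fields, because the translates of the image of $\cY(G)$ cover $\cY(G')$. Hence it holds for $G_1$ and for $G^{\ad}$.

Let $E_0$ be the composite of the reflex field of $G^{\ad}$ with an imaginary quadratic field in which $p$ splits. It is a CM-field. The class of $\mu_x$ in $\pi_1(G^{\ad})$ is defined over $E_0$, and every complex conjugation changes its sign. It therefore defines a homomorphism $X_*(S^{E_0})\to\pi_1(G^{\ad})$, where $S^{E_0}$ is the Serre group of $E_0$. Let $G_0$ be the central extension of $G^{\ad}$ whose maximal tori have the cocharacter groups
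\[
X_*(T^{\ad})\times_{\pi_1(G^{\ad})}X_*(S^{E_0}).
\]
Its derived group is simply connected. The cocharacter $(\mu_x^{\ad},\mu)$ defines a Shimura datum for $G_0$, with reflex field in $E_0$, for which every $\rho_x$ factors through $S$.

For $G_0$, the maps $w^{-1}\circ u_x\circ w$ and $u_x$ are analytic and equivariant, and they lift the same adjoint map. It suffices to compare them at $o_x$. With $y,\beta,g$ as above, $R(\beta)\circ f_w$ is an isomorphism $x\to y$. The Weil descent datum is defined by the Frobenius map, and so this isomorphism carries $wo_x$ to $o_yg$. Thus $u(wo_x)=[y,g]=w[x,1]$, and the statement holds for $G_0$.

Finally, $G_2=(G_0\times_{G^{\ad}}G)^\circ$ embeds in $G_0\times G_2^{\ab}$, and its completed reflex field is $E_v$. The statement therefore holds for $G_2$, and hence for $G$.
\end{proof}

\subsection{Reduction modulo $p$}

\begin{plain}\label{tubes}
We recall the local theory (Gleason 2021; Pappas and Rapoport 2024, \S3, and 2022, \S5). There is a surjective specialization map $\spe\colon M_x(C)/G(\Z_p)\to X_p(x)$. It is functorial in the group and the isocrystal, and commutes with $Z(\Q_p)$. It commutes with $\cW$, where inertia acts trivially on $X_p(x)$ and an arithmetic Frobenius element acts as $\Phi$. The fibre $]\Lambda[$ over $\Lambda$, called its \emph{tube}, is a connected open subspace. The map $G\to G^{\ad}$ induces isomorphisms on tubes. A closed embedding of reductive groups over $\Z_p$ induces a closed immersion on $M_x/G(\Z_p)$ and an injection on $X_p(x)$.
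\end{plain}

The tube of a point of $\Sh_p(\F)$ is its inverse image in $\Sh_p(\cO_C)$. It is an open polydisc, and is the same at every small finite level.

\begin{proposition}\label{T}
The canonical integral model $\Sh_p(G)$ exists. For all $x$, $\Lambda\in X_p(x)$, and $g\in G(\A_f^p)$, the map $u_x$ is an isomorphism from $]\Lambda[\,\times\{g\}$ onto the tube of a point of $\Sh_p(G)(\F)$. Every point arises in this way.
\end{proposition}

\begin{proof}
\emph{The datum $G_1$.} Embed it in a Siegel $p$-datum. At finite level, its model is finite over the Siegel model. For Siegel data, $u_x$ maps tubes isomorphically onto tubes by the Serre--Tate theorem. By \ref{tubes}, $u_x$ is therefore a closed immersion of $]\Lambda[$ into the inverse image of a Siegel tube. This inverse image is a finite disjoint union of tubes, each of the same dimension as $]\Lambda[$. As $]\Lambda[$ is connected, it maps isomorphically onto one of them.

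For the last statement we use two theorems of Kisin (2017, 2.2.3 and 1.3.11; for $p=2$, Kisin, Shin, and Zhu 2021, \S5):
\begin{itemize}
\item the abelian variety at any $s\in\Sh_p(G_1)(\F)$ is quasi-isogenous to the reduction of that at a special point $x$, compatibly with the $\ell$-adic and crystalline tensors;
\item $s$ is determined by its image in the Siegel variety and its crystalline tensors.
\end{itemize}
The quasi-isogeny turns the Dieudonn\'e module and level structure of $s$ into a pair $(\Lambda,g)$. Take $m\in\,]\Lambda[$ defined over a finite extension of $B(\F)$. The reduction of $u_x(m,g)$ has the same Siegel image and the same tensors as $s$, and so equals $s$.

\emph{The adjoint datum.} By its construction, $\Sh_p(G^{\ad})$ receives a pro-\'etale map from $\Sh_p(G_1)$, and is covered by the $G^{\ad}(\A_f^p)$-translates of the image (Kisin 2010, \S3.4; Kim and Madapusi Pera 2016). In view of \ref{tubes}, it suffices to show that the same translates of the image of $\cY(G_1)$ cover $\cY(G^{\ad})/G^{\ad}(\Z_p)$. Every element has the form $ah$, with $a$ coming from $G_1$ and $h\in G^{\ad}(\A_f)$. By weak approximation, $h\in q\,G^{\ad}(\Z_p)G^{\ad}(\A_f^p)$ for some $q\in G^{\ad}(\Q)^+$. But $aq\sim q^{-1}aq$, which again comes from $G_1$.

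\emph{The general case.} Choose levels $K,K'$, hyperspecial at $p$, such that $\Sh_K(G)\to\Sh_{K'}(G^{\ad})_{E_v}$ is finite \'etale. Let $\mathcal S_K$ be the normalization of the adjoint model in $\Sh_K(G)$.

Consider the covering over the tube of an $\F$-point of the adjoint model. By the last statement of Theorem \ref{unif}, each point over this tube lies on a set $u_x(]\Lambda[\,\times\{g\})$. By \ref{tubes} and the adjoint case, such a set is the image of a section over the whole tube. It is stable under inertia by Proposition \ref{weil}. The covering is therefore split over $B(\F)$. The completed local rings of a normal model are the rings of power-bounded functions on its tubes (de Jong 1995, 7.3.6). Hence $\mathcal S_K$ is finite \'etale over the adjoint model, and its tubes are the images of these sections.

In particular, the $\mathcal S_K$ are smooth. Their limit inherits the extension property from the adjoint model, because the test schemes are normal. It is therefore the canonical integral model.
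\end{proof}

\begin{theorem}\label{main}
Conjecture LR+ holds on the category of Shimura $p$-data of pre-abelian type. The bijection $\cL(G,X)\to\Sh_p(G,X)(\F)$ is the unique map that sends the class of $(\spe(m),g)$ to the reduction of $u_x(m,g)$, for all special $x$ and all $(m,g)\in Y_x$.
\end{theorem}

\begin{proof}
By Proposition \ref{T}, the reduction depends only on $\spe(m)$ and $g$. By Theorem \ref{unif}, it depends only on their class. The map is thus well defined, and it is surjective by Proposition \ref{T}.

Suppose that $(\Lambda,g)$ and $(\Lambda',g')$ have the same image. Then the two tubes map onto the same tube, and so there are points $m,m'$ over $\Lambda,\Lambda'$ with $u(m,g)=u(m',g')$. As $u$ is injective, $(m,g)\sim(m',g')$, and hence $(\Lambda,g)\sim(\Lambda',g')$.

The map commutes with $G(\A_f^p)$ and $Z(\Q_p)$ because $u$ does, and with $\Phi$ by Proposition \ref{weil}. It is functorial because $u$, $\spe$, and reduction are functorial and $\spe$ is surjective.
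\end{proof}

\begin{remark}
To keep track of connected components, Milne also admits zero-dimensional data $(T,Y)$, where $T(\R)/T(\R)^+$ acts transitively on the finite set $Y$. For these, an isomorphism $y\to y'$ is an element $t\in T(\Q)$ with $ty=y'$, and $u_y(o_yg)=[y,g]$. The theorem is immediate for them, and Lemma \ref{unique} applies to morphisms $(G,X)\to(T,Y)$. If $\eps\colon x\to x'$ has image $t\in T(\Q)$, and $x,x'$ have images $y,y'$, then Proposition \ref{geom} gives $[y,1]=[y',t]$. Thus $ty=y'$, and the theorem includes these data.
\end{remark}

\section{Complements}

\subsection{Restatement in terms of gerbs}

Let $\psi$ be the canonical morphism from the quasimotivic gerb to $\tilde S$ (Reimann 1997, Appendix B; signs as in Kisin, Shin, and Zhu 2021). The set of Langlands and Rapoport is the disjoint union of the sets
\[
S(\phi)=\varprojlim\nolimits_{K^p}I_\phi(\Q)\backslash X_p(\phi)\times X^p(\phi)/K^p
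\]
over the classes of admissible morphisms $\phi$. For a $p$-datum, these are the classes of the morphisms $\phi_x=\rho_x\circ\psi$ with $x$ special (Kisin 2017, 3.5.8, 3.5.11). Passing to the limit amounts to dividing by $Z(\Q)^-$, because $I_\phi(\Q)/Z(\Q)$ is discrete in $(I_\phi/Z)(\A_f)$.

\begin{theorem}\label{gerb}
For every Shimura $p$-datum of pre-abelian type, there is a bijection $\bigsqcup_\phi S(\phi)\to\Sh_p(G,X)(\F)$ commuting with $G(\A_f^p)$, $Z(\Q_p)$, and $\Phi$.
\end{theorem}

We first express the difference between this set and $\cL(G,X)$ by an invariant. For a $\Q$-torus $A$, let $\Pi(A)$ be the group of isomorphism classes of $A$-torsors with a given $\A_f$-point. It contains $A(\A_f)/A(\Q)$, with equality for $A=\Res_{K/\Q}\Gm$. An embedding of tori induces an injection on $\Pi$.

In the rest of this subsection, $K\subset L$ are finite Galois extensions of $\Q$, with $K$ a CM-field containing an imaginary quadratic field $K_0$ in which $p$ splits. Let $S^K\supset P^K$ be the corresponding quotients of $S\supset P$. Let $U_L$ be the image of $\tilde S^L(\A_f)$ in $\Pi(S^K)$ or in $\Pi(S^K/P^K)$. The rational points of these two tori are discrete in their $\A_f$-points. By class field theory, the $U_L$ are therefore compact, and they decrease to $0$ as $L$ grows. Hence a nested family of cosets of the $U_L$ determines a unique element.

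The morphism $\psi$ gives a tensor functor $R'$ from $\Rep(\tilde S^L)$ to representations of the gerb. Its realizations are isomorphic to $V\mapsto V\otimes\A_f^p$ and to $D$. Choose such isomorphisms; they are unique up to $\tilde S^L(\A_f)$. Then $\Isom(\phi_x,\phi_y)$, with its realizations, is obtained from $R'$ exactly as $I(x,y)(\Q)$ was obtained from $R$. It depends only on the torsor $\mathcal T'$ defined by $V\mapsto\Hom(\mathbf 1,R'V)$.

The realizations identify $\mathcal T$ with $\mathcal T'$ over $\A_f$. Their difference is an element of $\Pi(S^K/P^K)$, which runs through a coset of $U_L$ as the choices vary. Letting $L$ grow, we obtain
\[
a_v\in\Pi(S^K/P^K).
\]

\begin{proposition}\label{a}
The element $a_v$ is zero.
\end{proposition}

\begin{proof}
We shall vary $v$, and so we use the global gerb $\mathfrak K$ of Kottwitz (2014), with its localizations. For a torus $T$ split by $L$, the classes of morphisms from the level-$L$ quotient of $\mathfrak K$ to $T$ form the group $(X_*(T)\otimes\Z[V_L]_0)_{\Gal(L/\Q)}$. Here $\Z[V_L]_0$ is the group of formal sums of places of $L$ with coefficients summing to zero. The quotient of $\mathfrak K$ supported at $p$ and $\infty$ has the kernel and local properties that define the quasimotivic gerb, and these determine it (Reimann 1997, B2.7, B2.8). The class of $\psi$ is $\mu\otimes(\infty-v)$. In this way $a_v$ is defined for every finite prime $v$ of $\Qal$.

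For $\sigma\in\Gamma$, let $\lambda(\sigma)$ be the automorphism of $\tilde S$ that sends $\mu$ to $\sigma\mu$.

\emph{Two cocycles.} The isomorphisms from the functor $M\mapsto\sigma M$ on $\Rep(S^K)\subset\CM$ to the functor $\lambda(\sigma)^*$ form an $S^K$-torsor. The action of $\sigma$ on \'etale realizations gives it an $\A_f$-point. Let $t(\sigma)\in\Pi(S^K)$ be its class.

Next take a morphism $\mathfrak K\to\tilde S^L$ of class $\mu\otimes(\sigma^{-1}\infty-\infty)$, and trivialize it over $\A_f$. Its composite with $\tilde S^L\to S^K$ is trivial on the kernel of $\mathfrak K$, because $(1+\iota)\sigma\mu=(1+\iota)\mu$ in $S$. It is therefore an $S^K$-torsor with an $\A_f$-point. Its class is well defined modulo $U_L$, and in the limit we obtain $t'(\sigma)\in\Pi(S^K)$.

Both $t$ and $t'$, and hence $e=t-t'$, satisfy
\begin{equation}\label{cocycle}
e(\sigma\tau)=\lambda(\tau)e(\sigma)+e(\tau),\qquad e(\iota)=0 .
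\end{equation}
For $t$, this follows by composing isomorphisms, and from the action of $\iota$ on Betti homology. For $t'$, it follows from the relation $\tau\mu\otimes c=\mu\otimes\tau^{-1}c$ in the coinvariants. Modulo $U_L$, both depend only on $\sigma|L$. This is clear for $t'$, and for $t$ it is the main theorem of complex multiplication.

\emph{Their difference on a Weil group.} Let $w$ lie in the Weil group at any finite prime $v$. Then $\lambda(w)$ is the identity on $P$, and so $\Isom^\otimes(R,R\circ\lambda(w)^*)$ is an $S$-torsor. It is the image of $\mathcal T$ under $\lambda(w)-1\colon S/P\to S$. It has an $\A_f$-point, which is the identity away from the residue characteristic. At the residue characteristic, the inertial representation on $\lambda(w)^*V$ is the $w$-conjugate of that on $V$, and so a power of the Frobenius map identifies $D(V)$ with $D(\lambda(w)^*V)$. These identifications are the realizations of the isomorphism $f_w$ of \eqref{frob}. The class of the torsor is therefore $t(w)$.

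The same identifications are defined on all of $\Rep(\tilde S)$. For $R'$, the torsor comes from $(\lambda(w)\psi)\cdot\psi^{-1}$, whose class is
\[
w\mu\otimes(\infty-v)-\mu\otimes(\infty-v)=\mu\otimes(w^{-1}\infty-\infty).
\]
Its class in $\Pi(S^K)$ is thus $t'(w)$ modulo $U_L$. On subtracting and letting $L$ grow, we find that
\begin{equation}\label{key}
e(w)=(\lambda(w)-1)\,a_v .
\end{equation}

\emph{The cocycle $e$ vanishes.} Let $\sigma$ fix $K$. By the Chebotarev density theorem, $\sigma|L=w|L$ for some $w$ in some Weil group. As $\lambda(w)=1$ on $S^K$, \eqref{key} gives $e(\sigma)\in U_L$. This holds for all $L$, and so $e(\sigma)=0$. Thus $e$ is a cocycle on $\Gal(K/\Q)$. In particular, by \eqref{cocycle}, its image in $\Pi(S^{K_0})$ is zero.

Since $\iota$ is central in $\Gal(K/\Q)$, \eqref{cocycle} gives $\lambda(\iota)e=e$. The endomorphism $1+\lambda(\iota)$ of $S^K$ factors through $S^K\to S^{K_0}\to\Gm$, and so $2e=0$.

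Fix $\sigma$, and regard a character $\chi$ of $S^K$ as a homomorphism to $\Res_{K/\Q}\Gm$. An element of $K$ that is a square at all finite places is a square. Hence $e_\chi=\chi(e(\sigma))\in\A_{K,f}^\times/K^\times$ is a family of signs, indexed by the finite places and taken up to a common sign. It is multiplicative and Galois-equivariant in $\chi$, and compatible with enlarging $K$. We must show that the signs are all equal. This is so for the characters of $S^{K_0}$, and so we may suppose that $\chi$ has weight $0$.

Consider two finite places of $K$. Let $K'$ be a layer of the cyclotomic $\Z_2$-extension of $K$, so high that the element $\gamma$ of order two in $\Gal(K'/K)$ fixes the places above them. The characters of $S^{K'}$ of weight $0$ are the functions $\Gal(K'/\Q)\to\Z$ that change sign under $\iota$. The group $\langle\gamma,\iota\rangle$ has order four and $\chi$ is invariant under $\gamma$, so $\chi=\chi'+\gamma\chi'$ with $\chi'$ of weight $0$. Then $e_\chi=e_{\chi'}\cdot\gamma e_{\chi'}$ has the sign $+1$ at both places. Thus every $e_\chi$ is trivial. As the characters embed $S^K$ in a power of $\Res_{K/\Q}\Gm$, we obtain $e=0$.

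\emph{Conclusion.} Return to our fixed $v$. By \eqref{key}, $a_v$ is killed by the homomorphism
\[
(\lambda(w)-1)_w\colon S^K/P^K\to\prod\nolimits_w S^K,
\]
where $w$ runs over the decomposition group of $v$ in $\Gal(K/\Q)$. It remains to show that this homomorphism is an embedding. The decomposition group lies in $\Gal(K/K_0)$, and $X^*(S^K)\approx\Z[\Gal(K/K_0)]\oplus\Z$ is a permutation module for its action through $\lambda$. The coinvariants are therefore torsion-free, and the subgroup of $S^K$ fixed by all $\lambda(w)$ is connected. Its rational cocharacters are spanned by the Galois conjugates of $\sum_w w\mu$, and so it equals $P^K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gerb}]
Let $x,y$ be special points. Take $K\subset L$ so large that $\rho_x$ and $\rho_y$ factor through $\tilde S^L$, and the actions defining $I(x,y)$ and $I_x$ factor through $S^K$. By Proposition \ref{a}, the choices at level $L$ can be made so that $\mathcal T$ and $\mathcal T'$ are isomorphic, compatibly with their realizations. Hence $\phi_x$ and $\phi_y$ are conjugate if and only if $x$ and $y$ are isomorphic. Moreover, $S(\phi_x)$ is equivariantly isomorphic to the part of $\cL(G,X)$ indexed by $x$. Thus $\bigsqcup_\phi S(\phi)\approx\cL(G,X)$, and we apply Theorem \ref{main}.
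\end{proof}

\subsection{General Shimura varieties}

The argument starts from the uniformization of the adjoint Shimura varieties, and from the existence of special points in their isogeny classes. It obtains both from abelian varieties. For types $E_6$, $E_7$, and mixed $D$, the sets $\cY(G,X)$ and $\cL(G,X)$ are still defined, and Lemma \ref{unique} shows that there is at most one uniformization at each special point. I have not been able to prove that it exists at every prime, and I make no claim for these types.

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Berkovich, V. 1993. \'Etale cohomology for non-Archimedean analytic spaces. \emph{Publ. Math. IH\'ES} 78.
\item Blasius, D. 1994. A $p$-adic property of Hodge classes on abelian varieties. In \emph{Motives}, Proc. Sympos. Pure Math. 55, Part 2.
\item Borovoi, M. 1984. Langlands' conjecture concerning conjugation of connected Shimura varieties. \emph{Selecta Math. Soviet.} 3.
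\item Caraiani, A. and Scholze, P. 2017. On the generic part of the cohomology of compact unitary Shimura varieties. \emph{Ann. of Math.} 186.
\item Chen, M., Fargues, L., and Shen, X. 2021. On the structure of some $p$-adic period domains. \emph{Camb. J. Math.} 9.
\item Chevalley, C. 1951. Deux th\'eor\`emes d'arithm\'etique. \emph{J. Math. Soc. Japan} 3.
\item de Jong, A. J. 1995. Crystalline Dieudonn\'e module theory via formal and rigid geometry. \emph{Publ. Math. IH\'ES} 82.
\item Deligne, P. 1971. Travaux de Shimura. S\'eminaire Bourbaki 389.
\item Deligne, P. 1979. Vari\'et\'es de Shimura. In Proc. Sympos. Pure Math. 33, Part 2.
\item Deligne, P. 1982. Motifs et groupe de Taniyama. In Lecture Notes in Math. 900.
\item Fargues, L. and Scholze, P. 2021. Geometrization of the local Langlands correspondence. arXiv:2102.13459.
\item Gleason, I. 2021. On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties. arXiv:2107.03579.
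\item Gleason, I., Lim, D. G., and Xu, Y. 2022. The connected components of affine Deligne--Lusztig varieties. arXiv:2208.07195.
\item Gleason, I. and Louren\c co, J. 2022. On the connectedness of $p$-adic period domains. arXiv:2210.08625.
\item Kim, D. 2025. Uniqueness and functoriality of Igusa stacks. Preprint.
\item Kim, W. and Madapusi Pera, K. 2016. 2-adic integral canonical models. \emph{Forum Math. Sigma} 4.
\item Kisin, M. 2010. Integral models for Shimura varieties of abelian type. \emph{J. Amer. Math. Soc.} 23.
\item Kisin, M. 2017. Mod $p$ points on Shimura varieties of abelian type. \emph{J. Amer. Math. Soc.} 30.
\item Kisin, M., Shin, S. W., and Zhu, Y. 2021. The stable trace formula for Shimura varieties of abelian type. arXiv:2110.05381.
\item Kottwitz, R. 2014. $B(G)$ for all local and global fields. arXiv:1401.5728.
\item Langlands, R. P. 1976. Some contemporary problems with origins in the Jugendtraum. In Proc. Sympos. Pure Math. 28.
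\item Langlands, R. P. and Rapoport, M. 1987. Shimuravariet\"aten und Gerben. \emph{J. Reine Angew. Math.} 378.
\item L\"utkebohmert, W. 1993. Riemann's existence problem for a $p$-adic field. \emph{Invent. Math.} 111.
\item Madapusi, K. and Youcis, A. 2026. On canonicity for integral models of Shimura varieties with hyperspecial level. arXiv:2604.06442.
\item Milne, J. S. 1983. The action of an automorphism of $\mathbb C$ on a Shimura variety and its special points. In Progr. Math. 35.
\item Milne, J. S. 1999. Lefschetz motives and the Tate conjecture. \emph{Compositio Math.} 117.
\item Milne, J. S. 2009a. Points on Shimura varieties over finite fields: the conjecture of Langlands and Rapoport. Preprint, v4.00.
\item Milne, J. S. 2009b. Rational Tate classes. \emph{Mosc. Math. J.} 9.
\item Milne, J. S. 2026. On the Hodge, Tate, and standard conjectures for abelian varieties. arXiv:2612.32557.
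\item Milne, J. S. and Shih, K.-y. 1982. Conjugates of Shimura varieties. In Lecture Notes in Math. 900.
\item OpenAI 2026a. Milne's rationality conjecture for abelian varieties. Preprint, github.com/openai/math.
\item OpenAI 2026b. The rational Hodge conjecture for CM abelian varieties. Preprint, github.com/openai/math.
\item Pappas, G. and Rapoport, M. 2022. On integral local Shimura varieties. arXiv:2204.02829.
\item Pappas, G. and Rapoport, M. 2024. $p$-adic shtukas and the theory of global and local Shimura varieties. \emph{Camb. J. Math.} 12.
\item Rapoport, M. and Zink, T. 1996. \emph{Period spaces for $p$-divisible groups}. Ann. of Math. Studies 141.
\item Reimann, H. 1997. \emph{The semi-simple zeta function of quaternionic Shimura varieties}. Lecture Notes in Math. 1657.
\item Scholze, P. and Weinstein, J. 2020. \emph{Berkeley lectures on $p$-adic geometry}. Ann. of Math. Studies 207.
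\item Shen, X. and Wu, P. 2026. On $p$-adic uniformization of Shimura varieties. arXiv:2611.40550.
\item Vasiu, A. 1999. Integral canonical models of Shimura varieties of preabelian type. \emph{Asian J. Math.} 3.
\item Vasiu, A. 2012. On the Tate and Langlands--Rapoport conjectures for special fibres of integral canonical models of Shimura varieties of abelian type. arXiv:1210.6629.
\end{list}

\end{document}
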